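\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem-A}{Theorem A}
\newtheorem*{theorem-B}{Theorem B}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\bbC{\mathbb C}\def\bbN{\mathbb N}\def\bbQ{\mathbb Q}\def\bbR{\mathbb R}\def\bbZ{\mathbb Z}
\def\calD{\mathcal D}\def\calE{\mathcal E}\def\calO{\mathcal O}\def\calU{\mathcal U}
\def\calV{\mathcal V}\def\calW{\mathcal W}\def\calX{\mathcal X}\def\calY{\mathcal Y}\def\calZ{\mathcal Z}
\def\frakg{\mathfrak g}\def\gl{\mathfrak{gl}}\def\osp{\mathfrak{osp}}
\def\bfU{\mathbf U}\def\bfA{\mathbf A}\def\R{\mathrm R}\def\K{\mathrm K}\def\e{\mathrm e}
\def\xin{x_{\mathrm{in}}}\def\xout{x_{\mathrm{out}}}\def\sst{\mathrm{ss}}
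\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\pr}{pr}

\title[A categorification of super quantum groups]{Derived Hall algebras and a categorification of super quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We categorify the positive half of the quantum group of $\gl(m|n)$ for all $m,n$, and of every other basic classical Lie superalgebra whose odd roots are isotropic. The category consists of matrix factorizations on the moduli stack of a quiver with potential. Induction and restriction lift the product and the coproduct, and a PBW basis lifts to a semiorthogonal decomposition. The proof combines reflection functors along the Weyl groupoid with window categories.
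\end{abstract}

\maketitle

\section{Introduction and notation}

\subsection{Introduction}
Let $\frakg$ be a basic classical Lie superalgebra with a base of simple roots, and let $\bfU^+_\K$ be the positive half of its quantum group. If $\frakg$ is a Lie algebra, an integral form of $\bfU^+_\K$ is the Grothendieck ring of a monoidal category, by the work of Lusztig, Khovanov--Lauda and Rouquier \cite{L,KL,R}. An isotropic odd root changes the problem, because its generator has square zero. Using dg-algebras, Khovanov \cite{Kh} treated $\gl(1|2)$ and Khovanov--Sussan \cite{KS} treated $\gl(m|1)$. For $m,n\geqslant2$ there are two new difficulties: the even roots have square lengths of both signs, and there is a quartic Serre relation. To our knowledge no categorification was known in this range, even for $\gl(2|2)$.

Varagnolo and Vasserot \cite{VV} proposed to categorify super quantum groups by Hall algebras of quivers with potential. They attached a quiver with potential to each parity sequence, and mapped the corresponding half of the super toroidal algebra to the Grothendieck group of its category of singularities. In this paper we determine the structure of this category in finite type, and we find in it a categorification of $\bfU^+_\K$.

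From now on $\frakg$ is one of
\begin{equation}\label{list}
\gl(m|n),\qquad \osp(2m|2n),\qquad D(2,1;a),\qquad F(4),\qquad\qquad m,n\geqslant 1,
\end{equation}
with an arbitrary base. These are the cases in which all odd roots are isotropic. In \S\ref{sec:QP} we attach to the base a graded quiver with potential $(Q,W)$. For $\gl(m|n)$ it is the one of \cite{VV} with the affine vertex removed. Let $\calD$ be the category of graded matrix factorizations of $\Tr W$ on the moduli stack of representations of $Q$. It is monoidal for a twisted Hall product $\circ$. A bound on the weights of a matrix factorization at the origin cuts out a triangulated subcategory $\calU\subset\calD$. It contains the structure sheaves $\e_i$ of the stacks of one-dimensional representations.

\begin{theorem-A}\hfill
\begin{itemize}[leftmargin=8mm]
\item[$\mathrm{(a)}$] The category $\calU$ is monoidal. Induction and restriction make $\K_0(\calU)$ a twisted bialgebra, which is a free integral form of $\bfU^+_\K$.
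\item[$\mathrm{(b)}$] For $\gl(m|n)$ with its distinguished base, the products of the $\e_i$ generate $\calU$, and $\K_0(\calU)$ is Lusztig's integral form.
\end{itemize}
\end{theorem-A}

In case (b), the part of $\calU$ of dimension $\beta$ is thus the perfect derived category of the dg-algebra
$$\bfA_\beta=\REnd\Big(\bigoplus_{\alpha_{i_1}+\dots+\alpha_{i_r}=\beta}\e_{i_1}\circ\dots\circ\e_{i_r}\Big),$$
which plays the role of the quiver Hecke algebra. The theorem concerns the Grothendieck group itself, not its quotient by the radical of a pairing. We compute it by lifting the PBW theorem to the whole of $\calD$.

\begin{theorem-B}
There are objects $X_{\alpha,d}\in\calD$, for $\alpha$ a positive root and $d\in\bbZ$, whose derived endomorphism algebra is $\bbC$ if $\alpha$ is odd and $\bbC[y]$ if $\alpha$ is even. The ordered monomials in these objects with no repeated odd factor generate the components of a semiorthogonal decomposition of $\calD$. Each component is the perfect derived category of a polynomial ring. The same holds for $\calU$, with the objects $X_{\alpha,0}$.
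\end{theorem-B}

The precise statements are in \S\ref{sec:statements}. The proof has three parts. First, the odd and even reflections of the base act on the modules over the Jacobi algebra of $(Q,W)$. This classifies the modules which are semistable for a generic stability parameter. Next, a Mackey formula decomposes $\calD$ into window categories. Finally, each window category embeds in the category of matrix factorizations near a single polystable module. There, Kn\"orrer periodicity uses up the whole width of the window, and what is left is a polynomial ring or zero.

The quartic Serre relation comes from the quartic term of the potential. Indeed, the distinguished bases of $\gl(2|2)$ and of $D(2,1;a)$, with $a$ generic, have the same quiver, and their potentials differ by this term. The vector $\alpha_1+2\alpha_2+\alpha_3$ carries a root object for the second potential and none for the first.

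In \S\ref{sec:action} we also lift the action of a whole super quantum group on some of its modules. We do not treat $\osp(2m+1|2n)$ and $G(3)$, and we do not give a presentation of $\bfA_\beta$ by generators and relations.

\subsection{Relations with recent works}
Superalgebras without isotropic simple roots are categorified in \cite{HW,KKO}. A Floer-theoretic approach to $\gl(m|n)$ link homology is outlined in \cite{ALR}. Negu\c t \cite{N26} has recently introduced quivers with potential of orthosymplectic type. Using \cite{NT}, he proves that their localized K-theoretic Hall algebras surject onto halves of quantum affine and toroidal superalgebras.

The Hall product on $\calD$ is due to P\u adurariu \cite{P1}. The window categories come from \cite{SV,HLS}. They are the quasi-BPS categories of P\u adurariu--Toda, and they lift the slope subalgebras of \cite{N23}. Section \ref{sec:Hall} is a variant of results of \cite{P2,PT}, and we include proofs in our normalization. The weight argument in \S\ref{sec:rootobjects} is modelled on the support lemma of P\u adurariu--Toda. Our odd reflection is a form of the mutation of \cite{DWZ}, and our even reflection extends the one for preprojective algebras, see \cite{BK}. What is new is the determination of all generic window categories for the types \eqref{list}, and the categorification which results.

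\subsection{Notation}
We work over $\bbC$. Our triangulated categories are dg-enhanced and have grading shifts $q^a$, for $a$ in a lattice $P$. We set $\R=\bbZ[q^a\,;\,a\in P]$ and let $\K$ be its fraction field. The complex $\RHom$ is summed over all grading shifts. A set of objects \emph{generates} the smallest thick subcategory which contains it and is stable under grading shifts. For a $P$-graded dg-algebra $B$, let $\Perf(B)$ be the category generated by the free module.

\section{Super root systems and quivers with potential}\label{sec:QP}

\subsection{Root systems}\label{sec:roots}
Let $\Delta$ be the root system of $\frakg$ and $\Lambda$ the root lattice. Let $|\beta|\in\bbZ/2$ be the parity of $\beta\in\Lambda$. In the usual coordinates, the odd roots in the four cases are
$$\pm(\varepsilon_i-\delta_j),\qquad \pm\varepsilon_i\pm\delta_j,\qquad \pm\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3,\qquad \tfrac12(\pm\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3\pm\delta).$$
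Besides the invariant form $(\,,)$ we use two other forms invariant under the Weyl group. All three are diagonal, with the following square lengths.
$$\begin{array}{c|c|c|c|c}
\frakg&\text{vectors}&(\,,)&\langle\,,\rangle&\langle\,,\rangle_+\\\hline
\gl(m|n),\ \osp(2m|2n)&\varepsilon_i,\ \delta_j&1,\ -1&1,\ 0&2/3,\ 1/3\\
D(2,1;a)&\varepsilon_1,\varepsilon_2,\varepsilon_3&\sigma_1,\sigma_2,\sigma_3&1,\ 0,\ 0&\text{three numbers in }(0,1/2)\\
F(4)&\varepsilon_i,\ \delta&2,\ -6&0,\ 4&4/5,\ 8/5
\end{array}$$
The $\sigma_i$ are nonzero complex numbers with sum zero. Set $P=\bbZ\sigma_2+\bbZ\sigma_3$ for $D(2,1;a)$ and $P=\bbZ$ otherwise. We require that $\langle\,,\rangle_+=\langle\,,\rangle+\ell\circ(\,,)$ for a homomorphism $\ell:P\to\bbQ$. For $D(2,1;a)$ with $P$ of rank one, this is achieved by numbering the $\sigma_i$ so that $\sigma_2/\sigma_3>0$ and taking $\ell(\sigma_2+\sigma_3)$ slightly larger than $1/2$. The other cases are clear. The form $\langle\,,\rangle$ is integral on $\Lambda$. An odd root has $\langle\alpha,\alpha\rangle=\langle\alpha,\alpha\rangle_+=1$. An even root has $\langle\alpha,\alpha\rangle\in2\bbZ$, $(\alpha,\alpha)\neq0$ and $0<\langle\alpha,\alpha\rangle_+<2$.

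Let $\Pi=\{\alpha_i\,;\,i\in I\}$ be a base, with positive roots $\Delta_+$. It is a basis of $\Lambda$. Two vertices $i\neq j$ are \emph{adjacent} if $(\alpha_i,\alpha_j)\neq0$, or equivalently if $\alpha_i+\alpha_j$ is a root. The following facts are read off the lists of roots.
\begin{itemize}[leftmargin=11mm]
\item[(R1)] Distinct non-adjacent simple roots are also orthogonal for $\langle\,,\rangle$.
\item[(R2)] If $i$ is even and adjacent to $j$, the reflection in $\alpha_i$ takes $\alpha_j$ to $\alpha_j+\alpha_i$. Up to the Weyl group, the only exceptions are $(\alpha_i,\alpha_j)=(\delta_{n-1}-\delta_n,2\delta_n)$ for $\osp(2m|2n)$ and $(\varepsilon_3,\varepsilon_2-\varepsilon_3)$ for $F(4)$.
\item[(R3)] If $\alpha$ is an odd root and $\gamma$, $\gamma+2\alpha$ are roots, then $\gamma=-\alpha$.
\item[(R4)] The Dynkin graph is a tree, or has a single cycle, which is a triangle with an odd vertex.
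\end{itemize}
Call $i$ \emph{admissible} unless it is the vertex $i$ of an exception in (R2). For an admissible $i$, odd or even, the reflected base $r_i\Pi$ consists of
\begin{equation}\label{reflbase}
\alpha'_i=-\alpha_i,\qquad \alpha'_j=\alpha_j+\alpha_i\ \text{ for $j$ adjacent to $i$},\qquad \alpha'_k=\alpha_k\ \text{ otherwise}.
\end{equation}

\begin{lemma}\label{lem:connected}
Any two bases are related by a sequence of admissible reflections.
\end{lemma}

\begin{proof}
They are related by odd and even simple reflections \cite{Se}. Let $\alpha\in\Pi$ be non-admissible. Odd reflections lead from $\Pi$ to a base $\Pi'$ in which $\alpha$ is simple and admissible. For $\osp(2m|2n)$ take a base ending with $\delta_{n-1}-\delta_n$, $\delta_n\pm\varepsilon_m$. For $F(4)$ take
$$\varepsilon_3,\quad \tfrac12(-\delta+\varepsilon_1+\varepsilon_2-\varepsilon_3),\quad \tfrac12(\delta-\varepsilon_1+\varepsilon_2-\varepsilon_3),\quad \varepsilon_1-\varepsilon_2.$$
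Then go from $\Pi$ to $s_\alpha\Pi$ through $\Pi'$ and $s_\alpha\Pi'$.
\end{proof}

\subsection{Quivers and potentials}
The quiver $Q$ of $\Pi$ has vertex set $I$, an arrow $x_{ij}:i\to j$ for each ordered pair of adjacent vertices, and a loop $\omega_i$ at each even vertex. We grade the arrows by $P\times\bbZ$:
\begin{equation}\label{degrees}
\deg x_{ij}=\big((\alpha_i,\alpha_j),\,1+\langle\alpha_i,\alpha_j\rangle\big),\qquad
\deg\omega_i=\big((\alpha_i,\alpha_i),\,\langle\alpha_i,\alpha_i\rangle\big).
\end{equation}
The \emph{charge} of the degree $(a,d)$ is $\ell(a)+d$. Every arrow has positive charge. This is clear for the loops. For $x_{ij}$ with $i,j$ odd it follows from the Cauchy--Schwarz inequality. Otherwise, by (R2), the charge is $1-\langle\alpha,\alpha\rangle_+/2$ for an even root $\alpha\in\{\alpha_i,\alpha_j\}$.

Let $\calW_\Pi$ be the space of potentials which are homogeneous of degree $w=(0,2)$. It is finite dimensional. Two potentials are \emph{conjugate} if they differ by a degree-preserving automorphism of $\bbC Q$ fixing the vertices. These automorphisms form an algebraic group.

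\begin{example}
For $\gl(m|n)$ the graph is a chain. Each loop and each 2-cycle along an edge has degree $(-2,0)$ or $(2,2)$, and a cycle of degree $w$ is made of one of each kind. So $\calW_\Pi$ is spanned by the cycles $\omega_ix_{ij}x_{ji}$ with $i$ even, and $x_{i,i-1}x_{i-1,i}x_{i,i+1}x_{i+1,i}$ with $i$ odd. Nonzero coefficients can be normalized by rescaling the arrows. Hence a general potential is conjugate to the restriction to the chain of the potential in \cite[\S3.2]{VV}.
\end{example}

The second component of the degree of any cycle is even. This follows from (R4), because the triangle has degree $w$, see case (I) in the proof of Lemma \ref{lem:reflection}. So we can add $(0,h_j-h_i)$ to $\deg x_{ij}$, for suitable integers $h_i$, to bring all degrees into $P\times2\bbZ$. Let $\Gamma$ be the torus with character group $P\times2\bbZ$. It acts on representations of $Q$ by rescaling the arrows. The integers $h_i$ alter this action only by a change of basis at the vertices, and we ignore them in the rest of this section.

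\subsection{Reflection functors}
A \emph{$W$-module} is a finite dimensional representation of $Q$ which is a critical point of $\Tr W$. We view its dimension vector in $\Lambda$. Given a linear form $\theta:\Lambda\to\bbR$, a module $V$ is \emph{$\theta$-semistable} if $\theta(\dim V)=0$ and $\theta(\dim U)\leqslant0$ for all submodules $U$. These modules form an Abelian category $\Mod^\theta(W)$, closed under extensions of $W$-modules.

\begin{lemma}\label{lem:reflection}
Let $i$ be admissible and let $O\subset\calW_{r_i\Pi}$ be a dense open subset. For a general $W\in\calW_\Pi$ there is a $W'\in O$ such that, for each $\theta$ with $\theta(\alpha_i)\neq0$, there is an equivalence $\Mod^\theta(W)\simeq\Mod^\theta(W')$ which preserves the dimension vectors in $\Lambda$ and commutes with $\Gamma$.
\end{lemma}

\begin{proof}
We may assume that $O$ is stable under conjugation. Let $Q'$ be the quiver of $r_i\Pi$ and $J$ the set of vertices adjacent to $i$. For a representation $V$ set $V_J=\bigoplus_{j\in J}V_j$. The arrows at $i$ give maps $\xin:V_J\to V_i$ and $\xout:V_i\to V_J$. Set $z=\xout\xin$. Its components are the paths $z_{jk}:j\to i\to k$. Define $\xin',\xout',z'$ for $Q'$ in the same way.

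\smallskip
\emph{Step $1$ : the potential $W'$ for an odd vertex.}
By \eqref{degrees} we have $\deg z_{jk}+\deg z'_{kj}=w$. By (R3), and by parity if $j=k$, the quivers $Q$, $Q'$ cannot both have an arrow $j\to k$ with $j,k\in J$. So the pairs $(j,k)\in J^2$ are of three types. We compute degrees using (R1) and (R2).
\begin{itemize}[leftmargin=11mm]
\item[(I)] $Q$ has an arrow $a_{jk}:j\to k$. Then $\deg a_{kj}+\deg z_{jk}=w$.
\item[(II)] $Q'$ has an arrow $a'_{jk}:j\to k$. Then $\deg a'_{jk}=\deg z_{jk}$.
\item[(III)] Neither has one. Then $j\neq k$ and $\deg z_{jk}=(0,1)$.
\end{itemize}
The remaining arrows not incident to $i$ are the same in $Q$ and $Q'$. Call them $b$. We write $W$ as a potential in the letters $a,b,z$.

For $z_{jk}$ of type (I), the only term of length $\leqslant2$ which contains it is $a_{kj}z_{jk}$, because $a_{kj}$ has nonzero $P$-degree. For a general $W$ we can rescale its coefficient to $1$. A term $z_{jk}u$ of length $l\geqslant3$ is removed by the substitution $a_{kj}\mapsto a_{kj}-u$, which creates only terms of length $>l$. This process stops, since the charges are positive. The letters of type (III) have charge one. So a general $W$ is conjugate to a \emph{normal form}
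$$W=\sum_{\mathrm{(I)}}a_{kj}z_{jk}+\sum_{\mathrm{(III)},\,j<k}c_{jk}\,z_{jk}z_{kj}+\sum_{\mathrm{(III)}}z_{jk}u_{kj}+W_0,$$
where $c_{jk}\in\bbC^\times$, and $u_{kj}$, $W_0$ involve only $a$, $b$ and the letters $z$ of type (II).

Now regard the $z_{jk}$ as independent arrows, replace $\xin,\xout$ by $\xin',\xout'$, and set
$$\widetilde W=W-\sum_{j,k\in J}z_{jk}z'_{kj}.$$
After a change of variables, $\widetilde W$ is the sum of a nondegenerate quadratic form, in the arrows $a$ and the arrows $z$ of types (I) and (III), and of the following potential on $Q'$:
$$W'=\sum_{\mathrm{(II)}}a'_{jk}z'_{kj}-\sum_{\mathrm{(III)},\,j<k}c_{jk}^{-1}(z'_{jk}-u_{jk})(z'_{kj}-u_{kj})+W_0.$$
Here we have substituted $a_{jk}=z'_{jk}$ in type (I) and $z_{jk}=-a'_{jk}$ in type (II). Hence $\widetilde W$-modules and $W'$-modules are the same. The map $W\mapsto W'$ is an isomorphism between the irreducible varieties of normal forms for $Q$ and $Q'$. The conjugates of the normal forms are dense on both sides. Thus a general $W$ is conjugate to a normal form with $W'\in O$.

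\smallskip
\emph{Step $2$ : modules, for an odd vertex.}
Let $g\in\End(V_J)$ be the derivative of $\Tr W$ with respect to $z$. The equations of a $W$-module at the arrows incident to $i$ are $\xin g=0$ and $g\xout=0$. For a $\widetilde W$-module they are replaced by $g=\xout'\xin'$, $z\xout'=0$ and $\xin'z=0$. The equations at $a,b$ are the same on both sides. A $W$-module with $\xin$ surjective, and a $\widetilde W$-module with $\xout'$ injective, both amount to a solution $(a,b,z)$ of the latter equations and a subspace $S\subset V_J$ such that
$$z(S)=0,\qquad \im g\subset S,\qquad gz=0.$$
Namely $S=\Ker\xin=\im\xout'$.

\smallskip
\emph{Step $3$ : an even vertex.}
Now $Q'=Q$ as graded quivers. By (R2) the cycles $\omega_ix_{ij}x_{ji}$ have degree $w$, and no power of $\omega_i$ has degree $w$. As in Step 1, substitutions in $\xout$ remove all other terms containing $\omega_i$. So a general potential is conjugate to
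$$W=\omega_i\xin\xout+W_0,$$
where $W_0$ involves only $z$ and the arrows not incident to $i$. We set $W'=W$. Let $g$ be the derivative of $\Tr W_0$ with respect to $z$. The equations at $i$ are $\xin\xout=0$, $\omega_i\xin=-\xin g$ and $\xout\omega_i=-g\xout$. With $S=\Ker\xin$ for a surjective $\xin$, and with $S=\im\xout'$ for an injective $\xout'$, they both become
$$\im z\subset S\subset\Ker z,\qquad g(S)\subset S,\qquad gz=zg.$$

\smallskip
\emph{Step $4$ : stability.}
In both cases we have an equivalence of exact categories between the $W$-modules with $\xin$ surjective and the $W'$-modules with $\xout'$ injective. It commutes with $\Gamma$. It preserves the dimension vector in $\Lambda$ by \eqref{reflbase}, since $\dim V_i+\dim V'_i=\dim V_J$.

Assume that $\theta(\alpha_i)<0$, so that $\theta(\alpha'_i)>0$. A semistable $W$-module has $\xin$ surjective. Replacing $U_i$ by $\xin(U_J)$ in a submodule $U$ does not decrease $\theta$. So semistability can be tested on the submodules with $\xin$ surjective. Dually, a semistable $W'$-module has $\xout'$ injective, and semistability can be tested on the quotients with $\xout'$ injective. These are the same short exact sequences. For $\theta(\alpha_i)>0$ exchange the roles of $\xin$ and $\xout$.
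\end{proof}

\begin{proposition}\label{prop:modules}
A general $W\in\calW_\Pi$ has the following property. Let $\beta\in\bbN^I$ be nonzero and let $\theta$ have kernel $\Lambda\cap\bbQ\beta$.
\begin{itemize}[leftmargin=8mm]
\item[$\mathrm{(a)}$] If $\beta$ is not a multiple of a root, then $\Mod^\theta(W)=0$.
\item[$\mathrm{(b)}$] If $\beta$ is a multiple of $\alpha\in\Delta_+$, then $\Mod^\theta(W)$ is $\Gamma$-equivariantly equivalent to the category of finite dimensional modules over $\bbC$ if $\alpha$ is odd, and over $\bbC[y]$ if $\alpha$ is even. The simple objects have dimension $\alpha$, and $\deg y=((\alpha,\alpha),\langle\alpha,\alpha\rangle)$.
\end{itemize}
\end{proposition}

\begin{proof}
There are finitely many bases. Choose a path of admissible reflections from $\Pi$ to each of them, by Lemma \ref{lem:connected}. Apply Lemma \ref{lem:reflection} along each path, starting from its end. We find that a general $W$ can be reflected along all these paths. In case (a), follow the path to the base on which $\theta$ is positive. There is no nonzero semistable module there. In case (b), follow a path to a base containing $\alpha$, and stop as soon as $\alpha$ is simple. The semistable modules are then the modules supported at that vertex.
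\end{proof}

We fix such a potential $W$ from now on.

\section{Derived Hall algebras}\label{sec:Hall}

\subsection{Matrix factorizations}\label{sec:MF}
For $\beta\in\bbN^I$ let $X_\beta$ be the space of $\beta$-dimensional representations of $Q$. Set $G_\beta=\prod_iGL_{\beta_i}$ and $\calX_\beta=[X_\beta/G_\beta]$. Let $\calD_\beta$ be the category of $G_\beta\times\Gamma$-equivariant matrix factorizations of $\Tr W$. Equivalently, it is the $\Gamma$-equivariant category of singularities of the derived zero fiber. The twist by $w$ is a cohomological shift by two, and the twists by $P$ are the grading shifts. Set $\calD=\bigoplus_\beta\calD_\beta$.

The charge gives a central cocharacter of $G_\beta\times\Gamma$ which contracts $X_\beta$ to $0$. Hence $\calD_\beta$ is idempotent complete, and each object $M$ has a unique \emph{minimal model} $F\otimes\calO$ whose differential vanishes at $0$. The \emph{weights} of $M$ are the weights of the diagonal torus of $G_\beta$ in $F$.

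The same applies to products of the stacks $\calX_\beta$. By the Thom--Sebastiani theorem \cite{Pr,BFK}, the category on a product is generated by external products, and $\RHom$ between external products is the tensor product of the $\RHom$'s.

If the scalars act on $M\in\calD_\beta$ with weight $d_0$, we say that $M$ has \emph{degree} $d=d_0+\sum_{i\text{ odd}}\binom{\beta_i}2$ and \emph{class} $\xi=(\beta,d)$. The category $\calD$ is the direct sum of the subcategories $\calD_\xi$ of objects of class $\xi$. The structure sheaf $\e_i$ of $\calX_{\alpha_i}$ has class $(\alpha_i,0)$.

\subsection{Induction and restriction}
Let $\beta=\beta'+\beta''$. The stack of exact sequences $0\to V'\to V\to V''\to0$ with $\dim V'=\beta'$ and $\dim V''=\beta''$ has a proper map $p$ to $\calX_\beta$ and a smooth map $\pi$ to $\calX_{\beta'}\times\calX_{\beta''}$. Order the set $I$. Set $n_{ij}=1$ if $i,j$ are adjacent and $n_{ij}=0$ if not. We use the twist
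$$\Omega(V',V'')=\bigotimes_{i<j}\det\Hom(V'_i,V''_j)^{n_{ij}}\otimes\bigotimes_{i\text{ odd}}(\det V''_i)^{-\beta'_i}\ \Big[\sum_{i<j}(n_{ij}+|\alpha_i||\alpha_j|)\beta'_i\beta''_j\Big],$$
with parities taken in $\{0,1\}$. It is multiplicative in each variable. Hence the functor $\Ind=p_*\pi^*(-\otimes\Omega)$ gives a monoidal structure $M\circ N=\Ind(M\boxtimes N)$ on $\calD$, as in \cite{P1,VV}. On ind-completions, $\Ind$ has the right adjoint $\Res=\Omega^{-1}\otimes\pi_*p^!$. The relative dualizing complex of $p$ is the determinant of
$$\bigoplus_{h:i\to j}\Hom(V'_i,V''_j)-\bigoplus_i\Hom(V'_i,V''_i),$$
shifted by the relative dimension. Using \eqref{degrees} we obtain
\begin{equation}\label{omega}
\omega_p\otimes\Omega(V',V'')^{-1}\simeq q^{-(\beta',\beta'')}\,\Omega(V'',V')^{-1}[r],\qquad r\equiv|\beta'||\beta''|\pmod 2.
\end{equation}

Let $M\in\calD_\xi$. A class $\xi''$ is a \emph{tail} of $M$ if the component $\Res_{\xi',\xi''}M$ of class $(\xi',\xi'')$ is nonzero, where $\xi'=\xi-\xi''$. In particular $0$ and $\xi$ are tails of a nonzero $M$.

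For a cocharacter $\lambda$ of $G_\beta$, let $\eta(\lambda)$ be the sum of the positive $\lambda$-weights of $X_\beta$ minus the sum of those of the Lie algebra of $G_\beta$. For $\gamma\leqslant\beta$, let $\lambda_\gamma$ be a diagonal cocharacter acting with weight one on a subspace of dimension $\gamma$ and trivially on a complement.

\begin{lemma}\label{lem:boundary}
There is a rational character $\sigma_\beta$ of $G_\beta$ with the following property. Let $0\neq M\in\calD_\xi$ with $\xi=(\beta,d)$, and let $\gamma\leqslant\beta$.
\begin{itemize}[leftmargin=8mm]
\item[$\mathrm{(a)}$] The least degree of a tail of $M$ of dimension $\gamma$ is the minimum of $(\chi-\sigma_\beta)\cdot\lambda_\gamma+\eta(\lambda_\gamma)/2$ over the weights $\chi$ of $M$.
\item[$\mathrm{(b)}$] If $\xi''=(\gamma,d'')$ with $d''$ at most this number, then $\Res_{\xi',\xi''}M$ is a matrix factorization of finite rank.
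\end{itemize}
\end{lemma}

\begin{proof}
Let $F\otimes\calO$ be the minimal model, and let $\lambda_\gamma$ scale $V''$. Then $\pi_*p^*M$ is the tensor product of $F\otimes\calO_{X_{\beta'}\times X_{\beta''}}$, of the polynomial functions on the blocks $V''\to V'$ of the arrows, and of the Chevalley--Eilenberg complex of the unipotent radical. The generators of the last two factors have $\lambda_\gamma$-weight one. So the part of lowest $\lambda_\gamma$-weight of $\pi_*p^*M$ is that of $M|_{X_{\beta'}\times X_{\beta''}}$. It is minimal, nonzero and of finite rank. By \eqref{omega}, the corresponding tail has degree
$$\min_\chi\chi\cdot\lambda_\gamma+\sum_{i<j}n_{ij}\gamma_i\beta'_j+\sum_{i\text{ odd}}\binom{\gamma_i}2.$$
The last two sums differ from $\eta(\lambda_\gamma)/2$ by
$\frac12\sum_{i<j}n_{ij}(\gamma_i\beta_j-\gamma_j\beta_i)+\frac12\sum_{i\text{ odd}}\gamma_i(\beta_i-1)$.
This is linear in $\gamma$, and it defines $-\sigma_\beta$.
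\end{proof}

The following Mackey formula is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:Mackey}
Let $\beta_1+\beta_2=\gamma_1+\gamma_2$ be dimension vectors and $F$ an object on $\calX_{\beta_1}\times\calX_{\beta_2}$. The restriction of $\Ind F$ to $\calX_{\gamma_1}\times\calX_{\gamma_2}$ has an exhaustive filtration, natural in $F$. The layers are indexed by an integer $k\geqslant0$ and a $2\times2$ matrix $(t_{ab})$ of dimension vectors with row sums $\beta_a$ and column sums $\gamma_b$. A layer is obtained as follows:
\begin{itemize}[leftmargin=8mm]
\item apply $\Res\times\Res$ to get an object on $\prod_{a,b}\calX_{t_{ab}}$,
\item tensor it with a perfect complex, trivial for $k=0$, which lowers the degree of the factor $11$ by $k$ and raises the degree of the factor $22$ by $k$,
\item exchange the factors $12$ and $21$ and apply $\Ind\times\Ind$,
\item apply $q^{-(t_{12},t_{21})}[r]$ with $r\equiv|t_{12}||t_{21}|\pmod2$.
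\end{itemize}
If $\gamma_a=\beta_a$, the first layer has $t_{12}=t_{21}=0$ and $k=0$, and its inclusion is the unit of adjunction.
\end{lemma}

In particular, for $M,N\in\calD$,
\begin{equation}\label{tails}
\text{each tail of $M\circ N$ is the sum of a tail of $M$, a tail of $N$, and some $(0,k)$, $k\geqslant0$.}
\end{equation}

\subsection{Semistable objects}
Fix $\mu\in\bbR^I$. The \emph{slope} of a class $\xi=(\beta,d)$ with $\beta\neq0$ is $(d-\mu\cdot\beta)/\hgt\beta$. Let $\calD^\mu_\xi\subset\calD_\xi$ consist of the \emph{semistable} objects, those with no tail of slope smaller than that of $\xi$. By \eqref{tails}, a product of semistable objects of the same slope is semistable.

By Lemma \ref{lem:boundary}, there is a real character $\nu$ of $G_\beta$, depending only on $\xi$ and $\mu$, such that $M\in\calD_\xi$ is semistable if and only if all its weights $\chi$ satisfy
\begin{equation}\label{window}
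|(\chi-\nu)\cdot\lambda|\leqslant\eta(\lambda)/2
\end{equation}
for all $\lambda=\lambda_\gamma$. The upper bound for $\gamma$ is the lower bound for $\beta-\gamma$. Then \eqref{window} holds for all diagonal cocharacters. Indeed, modulo scalars any $\lambda$ is a sum of nested $\lambda_\gamma$'s, and $\eta$ is additive on such sums.

\begin{proposition}\label{prop:HN}
Let $\xi_1,\dots,\xi_r$ be classes with sum $\xi$ and strictly decreasing slopes. Induction is fully faithful on the category generated by $\calD^\mu_{\xi_1}\boxtimes\dots\boxtimes\calD^\mu_{\xi_r}$. The images of these categories form a semiorthogonal decomposition of $\calD_\xi$.
\end{proposition}

\begin{proof}
We use induction on $\hgt\beta$. Let $\xi=\xi'+\xi''$ with both dimensions nonzero, and let $t$ be the slope of $\xi''$. Consider the following condition on an object $F$ of class $(\xi',\xi'')$:
\begin{itemize}[leftmargin=8mm]
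\item[$(*)$] in the first variable all nonzero tails have slope $>t$, and in the second variable $F$ is semistable.
\end{itemize}
By induction, the category on the product is generated by external products of two components. By \eqref{tails} and adjunction, each of these either satisfies $(*)$ or is left orthogonal to all objects satisfying $(*)$. So the objects satisfying $(*)$ are generated by the external products of the first kind.

Let $F$ satisfy $(*)$. By Lemma \ref{lem:Mackey}, a tail of $\Ind F$ of slope $\leqslant t$ is a tail of $F$ in the second variable, and only the first layer contributes to $\Res_{\xi',\xi''}\Ind F$. So the unit $F\to\Res_{\xi',\xi''}\Ind F$ is invertible. This gives full faithfulness. It also gives semiorthogonality: compare two sequences by the slope of their last terms, then by the height of these terms, and use induction if the last terms agree.

Now let $M\in\calD_\xi$ not be semistable. Let $t$ be the least slope of a tail of $M$, and $\xi''$ a tail of slope $t$ of maximal height. By Lemma \ref{lem:boundary}, the object $F=\Res_{\xi',\xi''}M$ has finite rank. By transitivity of restriction it satisfies $(*)$. The cone of $\Ind F\to M$ has no tail of slope $<t$. Its tails of slope $t$ are tails of $M$ different from $\xi''$. The slopes of classes of dimension $\leqslant\beta$ form a discrete set, so after finitely many steps we reach a semistable object.
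\end{proof}

\section{Derived Hall algebras and super quantum groups}

\subsection{Super quantum groups}\label{sec:statements}
A \emph{twisted bialgebra} is an $\bbN^I$-graded algebra with a coproduct which is multiplicative for the product
\begin{equation}\label{twisted}
(a\otimes b)(c\otimes d)=(-1)^{|\beta||\gamma|}q^{-(\beta,\gamma)}\,ac\otimes bd,\qquad \deg b=\beta,\ \deg c=\gamma.
\end{equation}
The free $\K$-algebra on primitive generators $\e_i$, $i\in I$, is a twisted bialgebra. Its quotient by the radical of Lusztig's bilinear form is $\bfU^+_\K$. We use two standard facts \cite{Y,He,AAY}.
\begin{itemize}[leftmargin=11mm]
\item[(U1)] Any twisted $\K$-bialgebra generated by nonzero primitive elements $\e_i$ of degree $\alpha_i$ surjects onto $\bfU^+_\K$.
\item[(U2)] The dimension of $\bfU^+_\K$ in degree $\beta$ is the number of partitions of $\beta$ into positive roots with no repeated odd root.
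\end{itemize}
For an even root $\alpha$ set $[k]_\alpha!=\sum_{s\in S_k}q^{(\alpha,\alpha)l(s)}$. This is the quantum factorial up to a unit. Lusztig's integral form $\bfU^+$ is the $\R$-subalgebra generated by the $\e_i$ with $i$ odd and the $\e_i^k/[k]_{\alpha_i}!$ with $i$ even.

We define
$$\calU=\bigoplus_\beta\calU_\beta,\qquad\calU_\beta=\calD^0_{(\beta,0)}.$$
Thus $\calU$ consists of the objects of degree zero with no tail of negative degree. We call $\mu$ \emph{generic} if $1$ and the $\mu_i$ are linearly independent over $\bbQ$. Two classes then have the same slope only if they are proportional. Here are Theorems A and B in full.

\begin{theorem}\label{thm:A}\hfill
\begin{itemize}[leftmargin=8mm]
\item[$\mathrm{(a)}$] The category $\calU$ is monoidal. The functor $\Ind$ and the degree zero part of $\Res$ make $\K_0(\calU)$ a twisted bialgebra which is free over $\R$. There is an isomorphism of twisted bialgebras $\K_0(\calU)\otimes_\R\K\simeq\bfU^+_\K$ taking $[\e_i]$ to $\e_i$.
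\item[$\mathrm{(b)}$] Let $\frakg=\gl(m|n)$ with the base $\varepsilon_1-\varepsilon_2,\dots,\varepsilon_m-\delta_1,\dots,\delta_{n-1}-\delta_n$. Then the products of the $\e_i$ generate $\calU$, and $\K_0(\calU)=\bfU^+$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:B}
Let $\mu$ be generic. For $\alpha\in\Delta_+$ and $d\in\bbZ$ there is an object $X_{\alpha,d}\in\calD^\mu_{(\alpha,d)}$ such that the following hold.
\begin{itemize}[leftmargin=8mm]
\item[$\mathrm{(a)}$] $\REnd(X_{\alpha,d})$ is $\bbC$ if $\alpha$ is odd. It is $\bbC[y]$ if $\alpha$ is even, where $y$ has $P$-degree $(\alpha,\alpha)$ and cohomological degree $\langle\alpha,\alpha\rangle$.
\item[$\mathrm{(b)}$] The category $\calD$ has a semiorthogonal decomposition with one component for each monomial $X_{\xi_1}^{\circ k_1}\circ\dots\circ X_{\xi_r}^{\circ k_r}$, where the $\xi_s\in\Delta_+\times\bbZ$ have strictly decreasing slopes and $k_s=1$ for the odd $\xi_s$. The component is generated by the monomial, and is equivalent to
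$$\Perf\Big(\bigotimes_{\xi_s\ \mathrm{even}}\bbC[y_1,\dots,y_{k_s}]^{S_{k_s}}\Big).$$
\item[$\mathrm{(c)}$] The classes of these monomials, divided by the quantum factorials of the even factors, form an $\R$-basis of $\K_0(\calD)$.
\item[$\mathrm{(d)}$] If $\mu$ is small enough, depending on $\beta$, then $\mathrm{(b)}$ and $\mathrm{(c)}$ hold for $\calU_\beta$, with the monomials of dimension $\beta$ in the $X_{\alpha,0}$.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:B}}\label{sec:rootobjects}
By Proposition \ref{prop:HN} we must compute $\calD^\mu_\xi$ for each class $\xi=(\beta,d)$. Choose $\theta$ as in Proposition \ref{prop:modules} and let $X^\sst\subset X_\beta$ be the $\theta$-semistable locus. It is the semistable locus of a rational character of $G_\beta$ close to $\theta$.

\medskip
\emph{Step $1$ : restriction to $X^\sst$ is fully faithful on $\calD^\mu_\xi$.}
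We use the quantization theorem \cite{T,HL}. It says that an equivariant vector bundle has the same invariant cohomology on $X_\beta$ and on $X^\sst$ if, for each cocharacter $\lambda$ defining an unstable Kempf--Ness stratum, its $\lambda$-weights have absolute value $<\eta(\lambda)$.

Such a $\lambda$ pairs nontrivially with the stability character. So one of the nested $\lambda_\gamma$'s which make up $\lambda$ has $\gamma$ not proportional to $\beta$. For this $\gamma$ the inequality \eqref{window} is strict, because equality would give a tail of dimension $\gamma$ or $\beta-\gamma$ with the slope of $\xi$. Hence \eqref{window} is strict for $\lambda$. The theorem therefore applies to the bundles of homomorphisms between the terms of two minimal models. The claim follows.

A matrix factorization is supported on the critical locus. By Proposition \ref{prop:modules}(a), we get $\calD^\mu_\xi=0$ unless $\beta=k\alpha$ with $\alpha\in\Delta_+$. We assume this from now on.

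\medskip
\emph{Step $2$ : a local model.}
Let $Z\subset X^\sst$ be the critical locus. By Proposition \ref{prop:modules}(b), there is a unique stable $W$-module $N$ of dimension $\alpha$ fixed by the charge cocharacter. It is fixed by $\Gamma$. The space $E$ of its self-extensions as a $W$-module has dimension $e=0$ if $\alpha$ is odd. If $\alpha$ is even, it has dimension $e=1$ and coordinate $y$.

The quotient $X^\sst/\!\!/G_\beta$ is projective over the cone $X_\beta/\!\!/G_\beta$, so every point has a limit under the charge cocharacter. The only fixed point in $Z/\!\!/G_\beta$ is $N^{\oplus k}$. Hence $Z/\!\!/G_\beta$ is contracted to this point, and it lies in any $\Gamma$-stable affine neighborhood of it. The morphisms between two matrix factorizations on $X^\sst$ are the homogeneous components of a finitely generated graded module supported on $Z/\!\!/G_\beta$. These components do not change under completion at $N^{\oplus k}$. By Luna's slice theorem, the restriction to the formal neighborhood of $0$ in the $GL_k\times\Gamma$-module
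$$\Sigma=\Ext^1_Q(N,N)\otimes\gl_k$$
is therefore fully faithful.

The Hessian of $\Tr W$ on $\Ext^1_Q(N,N)$ has kernel $E$. It has degree $w$, which is not divisible by $2$ in $P\times2\bbZ$. So no weight space of $\Gamma$ is paired with itself, and
$$\Ext^1_Q(N,N)=E\oplus L\oplus L',$$
where $L,L'$ are $\Gamma$-stable, isotropic and dual to each other. The Hessian on $\Sigma$ is the tensor product of this form with the trace form. By the equivariant formal Morse lemma, $\Tr W$ is the sum of the Hessian and a function on $E\otimes\gl_k$. This function is zero, since $y$ has nonzero $P$-degree. By Kn\"orrer periodicity, the restriction of $M\in\calD^\mu_\xi$ has the form
\begin{equation}\label{Knorrer}
M_0\boxtimes(\text{Koszul factorization of }L\otimes\gl_k),
\end{equation}
where $M_0$ is an equivariant perfect dg-module over $\bbC[E\otimes\gl_k]$. The functor $M\mapsto M_0$ is fully faithful.

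\medskip
\emph{Step $3$ : weights.}
Assume that $k\geqslant2$ and $M\neq0$. Let $\lambda$ be the cocharacter of $GL_k$ which scales one copy of $N$. In $G_\beta$ it is conjugate to $\lambda_\alpha$. We have
$$\eta(\lambda)=(k-1)\big(\dim\Ext^1_Q(N,N)-1\big)=(k-1)(2\dim L+e-1).$$
The fiber of $M$ at $N^{\oplus k}$ is a subquotient of the representation $F$ in the minimal model. By \eqref{window}, its $\lambda$-weights lie in a fixed interval of length $\eta(\lambda)$. By \eqref{Knorrer}, this fiber is the tensor product of the fiber of $M_0$ at $0$, which is nonzero, and of the exterior algebra of $L\otimes\gl_k$. The extreme $\lambda$-weights of the exterior algebra differ by $2(k-1)\dim L$.

If $\alpha$ is odd this is a contradiction. So $\calD^\mu_\xi=0$ in that case.

If $\alpha$ is even, the two lengths are equal. This has two consequences. First, both ends of the interval are weights of $M$. By Lemma \ref{lem:boundary}, the object $M$ has a tail of dimension $\alpha$ with the slope of $\xi$, so $k$ divides $d$. Second, $\lambda$ acts on the fiber of $M_0$ with a single weight, which is independent of $M$. So $GL_k$ acts on this fiber through a fixed character $\kappa$, and $M_0$ lies in the category generated by $\kappa\otimes\bbC[\gl_k]$. We obtain a fully faithful functor
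\begin{equation}\label{embed}
\calD^\mu_\xi\to\Perf(B_k),\qquad B_k=\bbC[E\otimes\gl_k]^{GL_k}.
\end{equation}
For $k=1$ and either parity, we have such a functor directly by Step 2. The image of \eqref{embed} is thick, because $\calD^\mu_\xi$ is idempotent complete.

\medskip
\emph{Step $4$ : the case $k=1$.}
We prove that \eqref{embed} is an equivalence. This is clear if $\alpha$ is simple. In general $\alpha$ is primitive with connected support. After twisting by a character we may replace $G_\alpha$ by $G=G_\alpha/\bbC^\times$.

We use the following theorem \cite[thm.~3.2]{HLS}. Let $X$ be a quasi-symmetric representation of $G$ whose weights span the character space. Assume that the stability character lies in no hyperplane spanned by weights of $X$, and that no lattice point lies on the boundary of the polytope \eqref{window}. Then the bundles $F\otimes\calO$ with all weights in this polytope generate a subcategory of $D^b([X/G])$ which restricts isomorphically to $D^b([X^\sst/G])$.

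Our $X_\alpha$ is self-dual, and the two assumptions hold because $\theta$ and $\mu$ are generic. The sum of the irreducible such bundles is thus a tilting bundle on $X^\sst/G$. Hence every equivariant matrix factorization on $X^\sst$ is, up to direct summands, isomorphic to one whose terms are sums of these bundles, see \cite[\S5]{HLS}, \cite{Hi}. In other words, it comes from $\calD^\mu_\xi$.

Apply this to $\calO_Z$, viewed in the category of singularities. Its image under \eqref{embed} is a nonzero free module, so \eqref{embed} is an equivalence. We define $X_{\alpha,d}$ to be the preimage of $B_1$. This proves (a).

\medskip
\emph{Step $5$ : divided powers.}
Let $\alpha$ be even, let $k$ divide $d$, and set $X=X_{\alpha,d/k}$. Then $X^{\circ k}\in\calD^\mu_\xi$. Let $Y\in\Perf(B_k)$ be its image, and let $H$ be the cohomology of $\REnd(Y)$. The only nonzero tail of $X$ with the slope of $X$ is its own class. So Lemma \ref{lem:Mackey} filters $\REnd(X^{\circ k})$ with one layer for each $s\in S_k$. The layer is the bimodule $\bbC[y_1,\dots,y_k]$ twisted by $s$, with the shift $q^{-(\alpha,\alpha)l(s)}$ and an even cohomological shift. All layers are even, so $H$ has a filtration with the same layers.

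It follows that $\bbC[y_1,\dots,y_k]$ is its own centralizer in $H$. Hence it contains the image of $B_k$. It is finite over $B_k$, because $H$ is. Both are polynomial rings in $k$ variables, so $\bbC[y_1,\dots,y_k]$ and $H$ are free over $B_k$. Thus $B_k$ is, up to a shift, a direct summand of $\REnd(Y)=Y^\vee\otimes_{B_k}Y$. The latter lies in the category generated by $Y$. We conclude that $Y$ generates $\Perf(B_k)$ and that \eqref{embed} is an equivalence.

Let $B$ be any tensor product of algebras $B_k$. By the syzygy theorem, a perfect dg-module over $B$ is a finite iterated extension of shifts of $B$. So $-\otimes_B\bbC$ identifies $\K_0(\Perf B)$ with $\R$. Let $c\in\R$ be the class of $Y$, and let the bar denote the involution $q^a\mapsto q^{-a}$. The graded rank of $H$ over $B_k$ is
$$c\,\bar c=[k]_\alpha!\ \overline{[k]_\alpha!}.$$
The irreducible factors of $[k]_\alpha!$ are cyclotomic, so they are bar-invariant up to units. Hence $c$ is equal to $[k]_\alpha!$ up to a unit. Parts (b) and (c) now follow from Proposition \ref{prop:HN}.

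\medskip
\emph{Step $6$ : the category $\calU$.}
Take $\mu$ so small that, among the classes of dimension $\leqslant\beta$, those of positive degree have larger slope than all those of degree zero, and those of negative degree have smaller slope. Then the semistable objects of degree zero lie in $\calU$, and so do their products by \eqref{tails}. Conversely, for $M\in\calU_\beta$, the procedure in the proof of Proposition \ref{prop:HN} uses only tails of degree zero, and it stays in $\calU$. This proves (d). It also shows that, for small $\mu$, the objects $X_{\alpha,0}$ depend only on the ray of $\mu$, up to shifts.
\qed

\subsection{Proof of Theorem \ref{thm:A}}\hfill

\smallskip
\emph{Step $1$ : the bialgebra.}
The category $\calU$ is monoidal by \eqref{tails}. For $M\in\calU$, the degree zero part of $\Res M$ has finite rank by Lemma \ref{lem:boundary}. By transitivity it has no tail of negative degree in either variable. As in the proof of Proposition \ref{prop:HN}, it lies in the category generated by $\calU\boxtimes\calU$. By Theorem \ref{thm:B}, the module $\K_0(\calU)$ is free over $\R$. The external products of the components decompose the category generated by $\calU\boxtimes\calU$, so its Grothendieck group is $\K_0(\calU)\otimes_\R\K_0(\calU)$. We obtain a coproduct on $\K_0(\calU)$.

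Apply Lemma \ref{lem:Mackey} to the product of two objects of $\calU$. A layer contributes in degree zero only if $k=0$ and all four factors have degree zero. So the coproduct is multiplicative for \eqref{twisted}.

\smallskip
\emph{Step $2$ : proof of $\mathrm{(a)}$.}
Let $A\subset\K_0(\calU)\otimes_\R\K$ be the subalgebra generated by the primitive elements $[\e_i]$. By (U1) it surjects onto $\bfU^+_\K$. By (U2) and Theorem \ref{thm:B}(d), the spaces $\K_0(\calU_\beta)\otimes_\R\K$ and $(\bfU^+_\K)_\beta$ have the same finite dimension. So the inclusion and the surjection are both invertible.

\smallskip
\emph{Step $3$ : proof of $\mathrm{(b)}$.}
Write the positive roots as intervals $[a,b]=\alpha_a+\dots+\alpha_b$. Choose a small generic $\mu$ with $\mu_1\gg\mu_2\gg\dots>0$, and abbreviate $X_\alpha=X_{\alpha,0}$. A class $(\gamma,0)$ with $0<\gamma<[a,b]$ has smaller slope than $([a,b],0)$ exactly when $\gamma$ contains $\alpha_a$.

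Let $a<b$, and set $\alpha=[a,b]$ and $\alpha'=[a+1,b]$. Consider $Y=\e_a\circ X_{\alpha'}$. By Lemma \ref{lem:Mackey}, its restriction of class $((\alpha',0),(\alpha_a,0))$ is a shift of $X_{\alpha'}\boxtimes\e_a$. The counit gives a triangle in $\calU$
$$Y'\to Y\to C,\qquad Y'=q^{-(\alpha_a,\alpha')}X_{\alpha'}\circ\e_a\,[r],\qquad r\equiv|\alpha_a||\alpha'|,$$
and $(\alpha_a,0)$ is not a tail of $C$.

We claim that $C$ is semistable. If not, the proof of Proposition \ref{prop:HN} gives a tail of degree zero and of smaller slope which is the class of a nonzero semistable object. Its dimension is a root $[a,c]$ with $a<c<b$. By \eqref{tails}, the class $([a+1,c],0)$ is then a tail of $X_{\alpha'}$. This contradicts the semistability of $X_{\alpha'}$.

So $[C]=c\,[X_\alpha]$ for some $c\in\R$. Let $h_\gamma$ be the graded Euler characteristic of $\REnd(X_\gamma)$. It is $1$ for an odd root $\gamma$ and $(1-q^{(\gamma,\gamma)})^{-1}$ for an even one. Since $\RHom(Y',C)=0$, the complex $\REnd(C)=\RHom(Y,C)$ is the cone of $\RHom(Y,Y')\to\RHom(Y,Y)$. Lemma \ref{lem:Mackey} has a single layer for each of these two terms, and it gives
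$$c\,\bar c\,h_\alpha=\big(1-q^{-2(\alpha_a,\alpha')}\big)\,h_{\alpha_a}h_{\alpha'}.$$
One of the roots $\alpha_a,\alpha'$ is even, with square length $-2(\alpha_a,\alpha')$. The other has the parity and the square length of $\alpha$. So the right hand side is $h_\alpha$, and $c$ is a unit. Over $\bbC$ or $\bbC[y]$ a perfect dg-module is formal, and the class of a torsion module is not a unit. Hence a shift of $X_\alpha$ is a direct summand of $C$.

By induction on the height, each $X_\alpha$ lies in the category generated by the products of the $\e_i$. By Theorem \ref{thm:B}(d) these products generate $\calU$. Further, up to a unit, $[X_\alpha]$ is the iterated $q$-commutator of $\e_a,\dots,\e_b$. For an even $\alpha$ this is one of Lusztig's root vectors of $\gl(m)$ or $\gl(n)$, and its divided powers lie in $\bfU^+$ by \cite{L}. Hence $\K_0(\calU)\subset\bfU^+$. Conversely, $\K_0(\calU)$ is a ring which contains the generators of $\bfU^+$, by Theorem \ref{thm:B}(c).
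\qed

\subsection{Actions of the whole quantum group}\label{sec:action}
Fix $J\subset I$. Let $\calV\subset\calU$ consist of the objects with no nonzero tail of degree zero supported on $J$. Choose $\mu$ so that the roots supported on $J$ have the smallest slopes. By Theorem \ref{thm:B}, the category $\calV$ is generated by the monomials in the other roots. Its inclusion in $\calU$ has a left adjoint $\pr$, which kills $N\circ\e_j$ for all $j\in J$. The character of $\K_0(\calV)$ is that of the supersymmetric algebra of the nilradical attached to $J$.

For $j\in J$ and $N\in\calV_\beta$ set $F_jN=\pr(\e_j\circ N)$. Let $E_jN$ be the fiber of $\Res_{(\alpha_j,0),(\beta-\alpha_j,0)}N$ at the origin of the first factor. Both functors preserve $\calV$.

\begin{proposition}
Let $i,j\in J$ and $N\in\calV_\beta$. Up to even cohomological shifts, $E_iF_jN$ is isomorphic to $q^{-(\alpha_i,\alpha_j)}F_jE_iN\,[\,|\alpha_i||\alpha_j|\,]$ if $i\neq j$. If $i=j$, it is an iterated extension of this object, of $N$ and of $q^{-2(\alpha_i,\beta)}N[1]$.
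\end{proposition}

\begin{proof}
The only nonzero tail of degree zero of $\e_j\circ N$ supported on $J$ is $(\alpha_j,0)$. So $F_jN$ is the cone of a map $q^{-(\alpha_j,\beta)}N\circ\e_j\,[r]\to\e_j\circ N$ with $r\equiv|\alpha_j||\beta|$. Apply $E_i$, use Lemma \ref{lem:Mackey}, and apply $\pr$. The layer $E_iN\circ\e_j$ is killed, and the other layers are those in the statement.
\end{proof}

In the Grothendieck group we obtain, in dimension $\beta$,
$$E_iF_j-(-1)^{|\alpha_i||\alpha_j|}q^{-(\alpha_i,\alpha_j)}F_jE_i=\delta_{ij}\big(1-q^{-2(\alpha_i,\beta)}\big).$$
By Theorem \ref{thm:A}, the $F_j$ act by multiplication on a quotient of $\bfU^+_\K$, and the $E_j$ act by its skew derivations. So both families satisfy the Serre relations. After the usual rescaling of the $E_j$, this is an action of the whole quantum group of the Levi subalgebra attached to $J$. For instance, the inclusions of $\gl(m|n)$ in $\gl(m+1|n)$ and $\gl(m|n+1)$ yield the symmetric and exterior powers of the vector representation or of its dual.

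\appendix
\section{Proof of Lemma \ref{lem:Mackey}}\label{app}

The ind-completion of a category of matrix factorizations is the quotient of the ind-coherent sheaves on the derived zero fiber by the quasi-coherent ones. The functors $p_*,p^!,\pi_*,\pi^*$ preserve the latter. So it is enough to construct the filtration for ind-coherent sheaves, where we can use the base change theorems of \cite{DG,GR}. All maps below commute with $\Tr W$, and passing to derived zero fibers does not change their relative tangent complexes. We omit this operation from the notation.

Let $\calE(V,V')$ be the complex
$$\bigoplus_i\Hom(V_i,V'_i)\to\bigoplus_{h:i\to j}\Hom(V_i,V'_j)$$
in degrees $0,1$, and let $D(V,V')$ be its graded determinant. The maps $p$ and $\pi$ have relative tangent complexes $\calE(V',V'')$ and $\calE(V'',V')[1]$. Thus $\omega_p=D(V',V'')^{-1}$ and $\pi^!=\pi^*\otimes D(V'',V')$.

Let $\calZ$ be the derived fiber product, over $\calX_{\beta_1+\beta_2}$, of the two stacks of exact sequences. It parametrizes a representation $V$ with subrepresentations $U,U'$ of dimensions $\beta_1,\gamma_1$. By base change, $\Res\Ind F$ is the direct image from $\calZ$ of the $!$-pullback of $F$, twisted by a graded line bundle. Set
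$$V_{11}=U\cap U',\qquad V_{12}=U/V_{11},\qquad V_{21}=U'/V_{11},\qquad V_{22}=V/(U+U').$$
Let $\calZ_t$ be the smooth stack of such data with $\dim V_{ab}=t_{ab}$. The $\calZ_t$ are locally closed in $\calZ$ and they stratify it. Local cohomology gives a finite filtration indexed by $t$, with the closed strata first.

Relative to $\calX_{\beta_1+\beta_2}$, the tangent complex of $\calZ$ is $\calE(U,V/U)\oplus\calE(U',V/U')$. That of $\calZ_t$ has the same graded pieces, except that $\calE(V_{11},V_{22})$ occurs once instead of twice. So the normal complex of $\calZ_t$ in $\calZ$ is $\calE(V_{11},V_{22})$. By \cite[vol.~II, ch.~9, \S5]{GR}, the local cohomology along $\calZ_t$ has an exhaustive filtration whose layers are the $!$-restriction to $\calZ_t$ tensored by the symmetric powers of this complex.

Let $\calY_t$ parametrize the four exact sequences with middle terms $U$, $V/U$, $U'$, $V/U'$ and common outer terms $V_{ab}$. The map $g:\calZ_t\to\calY_t$ which forgets $V$ is a torsor under the vector bundle stack $\calE(V_{22},V_{11})[1]$. Hence $g^!=g^*\otimes D(V_{22},V_{11})$. Filtering by polynomial and Chevalley--Eilenberg degree, we see that $g_*\calO$ has layers the symmetric powers of $\calE(V_{22},V_{11})^\vee[-1]$.

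Finally, $\calY_t$ is the fiber product over $\prod\calX_{t_{ab}}$ of the stack of the first two sequences and the stack of the last two. By base change again, the layers are obtained by restriction, exchange of the factors $12$ and $21$, and induction, with the intermediate factor
$$\Sym^k\big(\calE(V_{11},V_{22})\oplus\calE(V_{22},V_{11})^\vee[-1]\big).$$
This factor has weight $-k$ in $V_{11}$ and weight $k$ in $V_{22}$. The graded line bundles $\Omega$ and $D$ are multiplicative in each variable. All their contributions cancel, except
$$\Omega(V_{12},V_{21})\otimes\Omega(V_{21},V_{12})^{-1}\otimes D(V_{21},V_{12})^{-1}.$$
By \eqref{omega} this is the shift in the statement. If $t_{12}=t_{21}=0$, the stratum is the diagonal. Its layer $k=0$ is given by the units of $(p_*,p^!)$ and $(\pi^*,\pi_*)$, whose composition is the unit of $(\Ind,\Res)$.
\qed

\end{document}
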